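# The Inverse-Square Tail of a Strongly Damped Two-Level System: A Proof in Real Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The long-time dynamics of a dissipative two-level system at zero temperature is determined without expanding in the damping or in the tunneling amplitude. For an Ohmic bath, the real-time spin correlation function is proved to obey $C(t)=-\alpha\chi^2/2t^2+O(t^{-2-\gamma})$ for every $\gamma<1/4$, where $\chi$ is the static susceptibility. This holds for every tunneling amplitude and cutoff frequency, and for all $0<\alpha<1$, which includes the Kondo regime. With a nonzero bias it holds for every $\alpha>0$. The spectral function is shown to be infinitely differentiable at all positive frequencies, and the Shiba relation holds together with all its derivatives. The same results are obtained for sub-Ohmic baths whenever the susceptibility is finite.

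## I. INTRODUCTION

A tunneling defect in a metal, the flux in a superconducting ring and a magnetic impurity among conduction electrons share one low-energy description: two states coupled to a continuum of oscillators [1]. A basic question is how such a system loses the memory of its state when only zero-point fluctuations are left to disturb it.

With $\hbar=1$, the spin-boson Hamiltonian is
$$
H_h=-\tfrac12\Delta\sigma_x-h\sigma_z+H_B+\sigma_z\phi(g),\qquad H_B=\int_0^\infty\omega\,a^\dagger(\omega)a(\omega)\,d\omega . \tag{1}
$$
Here $\Delta>0$, the bias is $2h$, and $\phi(f)=a(f)+a^\dagger(f)$. The bath is specified by
$$
J(\omega)=g(\omega)^2=\tfrac12\alpha\,\omega_c^{1-s}\omega^s e^{-\omega/\omega_c},\qquad 0<s\le1 . \tag{2}
$$
The Ohmic case is $s=1$. There $\alpha$ is the usual damping constant, and $1/2<\alpha<1$ is the Kondo regime. The quantities to be compared are the ground-state correlation of the spin and that of the free bath:
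$$
c(t)=\langle\sigma_z(t)\sigma_z\rangle-\langle\sigma_z\rangle^2,\qquad
W(t)=\int_0^\infty J(\omega)e^{-i\omega t}d\omega=\frac{\alpha\,\Gamma(1+s)\,\omega_c^{1-s}}{2(\omega_c^{-1}+it)^{1+s}} . \tag{3}
$$
The symmetrized function is $C(t)=\mathrm{Re}\,c(t)$.

The dilute bounce gas approximation (DBGA) gives $C\sim t^{-2(1-\alpha)}$, and Leggett *et al.* [1] left the long-time behavior in the Kondo regime unresolved. Qureshi [2] went beyond the DBGA with a second-order memory function and arrived at a $t^{-2}$ decay, as suggested by Shiba's relation [3]. The expected amplitude is due to Sassetti and Weiss [4], who rearranged the series in $\Delta$ term by term. Other formal derivations cover the biased and sub-Ohmic models [5]. Form-factor expansions and the numerical renormalization group support the same law [6]. None of these arguments controls a remainder at long times.

Rigorous work at strong coupling has relied on the Ising representation in imaginary time [7–9]. In that setting the Shiba relation was treated by Newman and Spohn, and sharp asymptotics for subcritical long-range lattice models were proved by Aoun [10]. Such results cannot determine $C(t)$. A singularity of the spectrum at a positive frequency is exponentially small in imaginary time, but can dominate in real time. In real time, relaxation has been proved at small coupling [11]. A commutator theory at arbitrary coupling exists [12], but it allows excited eigenvalues and assumes better infrared behavior than (2). I know of no earlier proof of the real-time $t^{-2}$ law in the Kondo regime.

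Here I prove that $c(t)=\chi^2W(t)$ up to a smaller power of $t$, assuming only that the static susceptibility is finite. I also verify this assumption for $s=1$, $\alpha<1$, and for every biased system.

Two ideas are borrowed. The compactness argument for the ground state follows Hasler, Hinrichs and Siebert [8]. The use of a dilation restricted to slow modes, one frequency band at a time, comes from work on weakly coupled quantum electrodynamics by Fröhlich, Griesemer and Sigal and by Bony and Faupin [13]. Their small coupling constant is replaced here by inequality (9) at low energy and by Proposition 4 at all other energies.

## II. NON-PERTURBATIVE ESTIMATES

I set $\omega_c=1$. The sign $\lesssim$ hides constants that do not depend on time or on frequency scales. The second quantization of a one-boson operator $b$ is $d\Gamma(b)$, and $N=d\Gamma(1)$. I use freely the standard bounds
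$$\|a(f)\psi\|\le\|f/\sqrt\omega\|\,\|H_B^{1/2}\psi\|,\qquad \|a^\dagger(f)\psi\|^2=\|a(f)\psi\|^2+\|f\|^2\|\psi\|^2 .$$

### A. The static condition

Let $E(h)=\inf\mathrm{spec}\,H_h$, a concave function. I call the susceptibility *finite* at $h$ if there are numbers $m$ and $\kappa$ such that
$$
E(h+u)\ge E(h)-mu-\kappa u^2\qquad\text{for all real }u. \tag{4}
$$
Then $m=-E'(h)$ is the magnetization.

**Lemma 1.** *Condition (4) holds (a) for $h\neq0$ and all $\alpha$ and $s$, and (b) for $h=0$, $s=1$ and $\alpha<1$.*

*Proof.* The Feynman–Kac formula [9] gives $E(h)=-\Delta/2-\lim_{\beta\to\infty}\beta^{-1}\ln Z_\beta(h)$. Here $Z_\beta$ is the partition function of a path $X_\tau=\pm1$ on $[0,\beta]$, with flip rate $\Delta/2$, field $h$ and ferromagnetic pair interaction $W(-i|\tau-\tau'|)$. It is a limit of lattice Ising partition functions [7].

By the GHS inequality [14], $m_\beta=\beta^{-1}\partial_h\ln Z_\beta$ is concave for $h\ge0$. Since it is odd and bounded by 1,
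$$m_\beta'(h)\le\min\{1/|h|,\,m_\beta'(0)\}.$$
This proves (a) for $|u|\le|h|/2$. For larger $|u|$, use $|E(h+u)-E(h)|\le|u|$.

For (b) it suffices to bound $m_\beta'(0)=\beta^{-1}\iint\langle X_\tau X_{\tau'}\rangle$ uniformly in $\beta$. By the Fortuin–Kasteleyn comparison [15], $\langle X_\tau X_{\tau'}\rangle$ is at most the probability that $\tau$ and $\tau'$ are connected in an independent percolation model. In that model the line is cut at Poisson points of rate $\Delta/2$, and pairs of points are joined with intensity $2W(-i|\tau-\tau'|)\le\alpha/|\tau-\tau'|^2$.

Fix $\ell>2$ with $\alpha(1+1/\ell)^2<1$. Let $c_j$ be the first cut in $[j\ell,j\ell+1]$, or $j\ell$ if there is none. Contract each interval $(c_j,c_{j+1})$ to a site. Given the cuts, different pairs of sites are joined independently. The contracted model is therefore dominated by independent percolation on $\mathbb Z$, with bond probabilities $1-e^{-y_n}$ at distance $n$, where
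$$y_1<\infty,\qquad y_n=\frac{\alpha(\ell+1)^2}{((n-1)\ell-1)^2}\quad(n\ge2).$$
Such a model does not percolate when $\limsup n^2y_n\le1$ [16]. This remains true after multiplying all $y_n$ by a factor slightly above 1. The model is thus strictly subcritical, and its mean cluster size is finite [17]. This bounds $m'_\beta(0)$. ∎

From now on (4) is assumed. When $m\ne0$, the oscillators must be referred to their displaced equilibrium positions, $a\to a-mg/\omega$. After subtracting $E(h)$, the Hamiltonian is
$$
H=K+H_B+G\phi(g),\qquad G=\sigma_z-m, \tag{5}
$$
where $K=-\frac12\Delta\sigma_x-(h+2mE_r)\sigma_z+m^2E_r-E(h)$ and $E_r=\int J/\omega$.

The displacement is unitary if it is restricted to frequencies above a positive cutoff. The resulting operators converge to $H$ in the norm resolvent sense as that cutoff is removed. Hence $\inf\mathrm{spec}(H-u\sigma_z)=E(h+u)-E(h)$. In particular $\inf\mathrm{spec}\,H=0$, and (4) becomes
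$$
\pm uG\le H+\kappa u^2 . \tag{6}
$$
Write $R(z)=(H-z)^{-1}$ and $r(\lambda)=R(-\lambda)$. Taking $u=\sqrt\lambda$ gives
$$
\|r(\lambda')^{1/2}G\,r(\lambda)^{1/2}\|\lesssim\lambda^{-1/2}\qquad(\lambda'\ge\lambda>0). \tag{7}
$$
The commutation relations give the pull-through formula
$$
a(\omega)R(z)=R(z-\omega)\,[a(\omega)-g(\omega)GR(z)]. \tag{8}
$$

### B. Separating the slow oscillators

For small $\Lambda>0$, call the modes with $\omega<\Lambda$ slow and the others fast. Superscripts $<$ and $>$ denote these parts. Put
$$
H_\Lambda=K+H_B^>+G\phi(g^>),\qquad H^0=H_\Lambda+H_B^<,\qquad\delta=\Lambda^{s/2}.
$$
Since $H_\Lambda$ is the compression of $H$ to the slow vacuum, it also satisfies (6) and (7).

Let $f$ be supported in $(0,\Lambda)$, with $|f|\lesssim\omega^{s/2}$. The operator $\phi(f)$ commutes with $H_\Lambda$ and $G$, so the *operator* $\phi(f)/\delta$ may be substituted for $u$ in (6). Because $\phi(f)^2\lesssim\delta^2(H_B^<+\Lambda)$, this gives
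$$
\pm G\phi(f)\le\delta H_\Lambda+\kappa\phi(f)^2/\delta\lesssim\delta\,(H^0+\Lambda). \tag{9}
$$
The slow modes are therefore weakly coupled, whatever the value of $\alpha$. The forms $H+\Lambda$ and $H^0+\Lambda$ agree up to a factor $1+O(\delta)$. For each fixed $F\in C_c^\infty$, it follows that
$$
e_\Lambda:=\inf\mathrm{spec}\,H_\Lambda\lesssim\delta\Lambda,\qquad\|F(H/\Lambda)-F(H^0/\Lambda)\|\lesssim\delta . \tag{10}
$$

Let $P_j$ project $L^2(0,\infty)$ onto the functions supported in $[2^{-j},2^j]$ and constant on dyadic intervals of length $2^{-j}$. These projections have finite rank. They tend strongly to 1 in both $L^2(d\omega)$ and $L^2(\omega\,d\omega)$.

**Lemma 2.** *$H$ has a unique ground state $\Omega$. For small $\Lambda$, the spectral subspace of $H_\Lambda$ for $[0,\Lambda/2]$ is one-dimensional.*

*Proof.* By (10) this subspace is nonzero. Let $\Lambda=\Lambda_n\to0$. Choose in the subspace unit vectors $\psi_n$, with the slow modes empty, whose spectral support lies within $\Lambda^3$ of some $x_n\in[0,\Lambda/2]$. For $\omega>\Lambda$,
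$$
a(\omega)\psi_n=(H_\Lambda-x_n+\omega)^{-1}\big[-g(\omega)G\psi_n+a(\omega)(H_\Lambda-x_n)\psi_n\big].
$$
The second term is $O(\Lambda^{3/2})$ in $L^2(d\omega)$. The first is $\lesssim g(\omega)/\sqrt\omega$ by (7), and is equicontinuous on compact subsets of $(0,\infty)$.

Thus $\langle\psi_n,N\psi_n\rangle$ is bounded, and $\limsup_n\langle\psi_n,d\Gamma(1-P_j)\psi_n\rangle\to0$ as $j\to\infty$. Up to an arbitrarily small error, the $\psi_n$ lie in one finite-dimensional space. A subsequence therefore converges in norm, and its limit has zero energy.

In the representation where $\sigma_z$ and the real fields are diagonal, $e^{-H}$ improves positivity. The ground state is consequently unique and strictly positive [18]. If the subspace had dimension at least two along a sequence $\Lambda_n\to0$, the construction would give two orthogonal ground states. ∎

The averages in (3) are taken in $\Omega$. Iterating (8) gives its boson amplitudes:
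$$
A_k:=a(\omega_1)\cdots a(\omega_k)\Omega=(-1)^k\prod_ig(\omega_i)\sum_\pi r(\lambda_k)G\cdots r(\lambda_1)G\Omega, \tag{11}
$$
where $\pi$ runs over permutations and $\lambda_j=\omega_{\pi(1)}+\dots+\omega_{\pi(j)}$.

Put $\xi=G\Omega$. By (7), $\|r(\lambda)^{1/2}\xi\|\lesssim1$ for all $\lambda>0$. Splitting each resolvent in (11) into two square roots and using (7) gives
$$
\Big\|\prod_i(\omega_i\partial_{\omega_i})^{n_i}A_k\Big\|\lesssim\prod_i(1+\omega_i)^{n_i}\frac{g(\omega_i)}{\sqrt{\omega_i}} . \tag{12}
$$
Indeed, a derivative either acts on $g$ or inserts a factor $\omega_ir(\lambda_j)$ of norm at most 1. In particular, the first two moments of $N^<$ in $\Omega$ are $O(\delta^2)$.

The bound on $r(\lambda)^{1/2}\xi$ also shows that $\xi\perp\Omega$. With $\mu$ the spectral measure of $H$ in $\xi$,
$$
c(t)=\int e^{-ixt}\mu(dx),\qquad\chi:=2\int\frac{\mu(dx)}x<\infty . \tag{13}
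$$
This $\chi$ is Kubo's zero-frequency response of $\sigma_z$ to $h$. It is positive, because the strictly positive vector $\Omega$ is not an eigenvector of $\sigma_z$.

Let $p$ project onto the ground state of $H_\Lambda$, with the slow modes arbitrary. Let $q\le p$ be the rank-one projection in which the slow modes are also empty. Then $p-q\le N^<$.

Apply (10) to a function equal to 1 on $[0,1/8]$ and vanishing beyond $1/4$. By Lemma 2, $\|(1-p)u\|\lesssim\delta\|u\|$ whenever $u$ has energy at most $\Lambda/8$. Together with the bound on $N^<$, this gives $\|(1-q)\Omega\|\lesssim\delta$. Hence
$$
\|(1-p)u\|+\|qu\|\lesssim\delta\|u\|\qquad\text{for }u\in\mathrm{Ran}\,1_{(0,\Lambda/8]}(H). \tag{14}
$$
Taking scalar products with such $u$, one finds for every $w$ that
$$
\|1_{(0,\Lambda/8]}(H)w\|\lesssim\delta\|w\|+\|(N^<)^{1/2}w\|. \tag{15}
$$

### C. The spectral weight at low frequency

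Write $F_\Lambda(x)=F(x/\Lambda)$.

**Proposition 3.** *For small $\Lambda$ and $F\in C_c^\infty(-\frac1{16},\frac1{16})$,*
$$
\Big|\int F_\Lambda\,d\mu-\chi^2\int_0^\infty F_\Lambda J\,d\omega\Big|\lesssim\|F\|_{C^3}\,\Lambda^{1+s+s^2/4}. \tag{16}
$$

*Proof.* I show that the low-energy part of $\xi$ is nearly a one-boson state. Allow $F$ to be supported in $(-\frac18,\frac18)$, and put
$$
u=F_\Lambda(H)\xi,\qquad f=gF_\Lambda,\qquad\rho=\int\frac{\mu(dx)}x\,\frac{\delta^2}{(x+\delta)^2},\qquad\eta=\rho^{1/2}+\delta^{1/2}.
$$
The claim is
$$
\|u+\chi a^\dagger(f)\Omega\|\lesssim\|F\|_{C^3}\,\Lambda^{(1+s)/2}\,\eta . \tag{17}
$$

The Helffer–Sjöstrand formula gives $F_\Lambda(x)=\int\nu(dz)(x-z)^{-1}$, with $\nu$ supported in $|z|\le\Lambda$ and
$$\int|\nu|(dz)\,(\Lambda/|\mathrm{Im}\,z|)^2\lesssim\Lambda\|F\|_{C^3}.$$
Define $y(\zeta)=GR(\zeta)\xi-\frac12\chi\Omega$. From (8) and (11), for $0<\omega<\Lambda$,
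$$
a(\omega)u+\chi f(\omega)\Omega=-g(\omega)\int\nu(dz)\,R(z-\omega)\,[y(z)+y(-\omega)]. \tag{18}
$$

To estimate $y$, let $w_0=Gr(\delta)\xi$, and let $w_0^\perp$ be its part orthogonal to $\Omega$. Then
$$
y(\zeta)=G[R(\zeta)-r(\delta)]\xi+\big(\langle\xi,r(\delta)\xi\rangle-\tfrac12\chi\big)\Omega+w_0^\perp .
$$
Apply $\Lambda r(\Lambda)$ to the three terms, with $|\zeta|\le\Lambda\le\delta$.

* By (7), $\|\Lambda r(\Lambda)Gv\|\lesssim\|(H+\Lambda)^{1/2}v\|$. The first term is therefore $\lesssim M(\zeta)\rho^{1/2}$, where $M(\zeta)^2=\sup_{x>0}x(x+\Lambda)/|x-\zeta|^2\ge1$.
* The second term is at most $(\chi\rho/2)^{1/2}$, by the Schwarz inequality.
* Equations (7) and (8) give $\|w_0\|\lesssim\delta^{-1/2}$ and $\|a(\omega)w_0\|\lesssim g(\omega)(\omega\delta)^{-1/2}$. Using (15) at scale $8x$, we get $\|1_{(0,x]}(H)w_0\|\lesssim x^{s/2}\delta^{-1/2}$ for all $x>0$. The third term is thus $\lesssim\Lambda^{s/2}\delta^{-1/2}=\delta^{1/2}$.

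Together these give $\|\Lambda r(\Lambda)y(\zeta)\|\lesssim M(\zeta)\eta$. Now $M(z)\lesssim\Lambda/|\mathrm{Im}\,z|$ and $M(-\omega)\le(\Lambda/\omega)^{1/2}$. Also $\|R(z-\omega)(H+\Lambda)\|\lesssim\Lambda/|\mathrm{Im}\,z|$. Hence
$$
\|a(\omega)u+\chi f(\omega)\Omega\|\lesssim\|F\|_{C^3}\,\eta\,g(\omega)(\Lambda/\omega)^{1/2}. \tag{19}
$$

Let $w=u+\chi a^\dagger(f)\Omega$, and use
$$\|w\|\le\|(1-p)w\|+\|qw\|+\|(N^<)^{1/2}w\|.$$
The first two terms are $\lesssim\delta(\|u\|+\|f\|)$. This follows from (14), the bounds on $(1-p)\Omega$ and $N^<$, and the identities $qa^\dagger(f)=0$ and $[p,a^\dagger(f)]=0$.

For the last term, $a(\omega)w$ is the vector in (19) plus $\chi a^\dagger(f)a(\omega)\Omega$. The latter has norm $O(\delta\|f\|)$ in $L^2(0,\Lambda)$, by the second moment of $N^<$. Finally, $\|f\|\lesssim\|F\|_\infty\Lambda^{(1+s)/2}$ and $\|u\|\le\|w\|+O(\|f\|)$. Absorbing the term $\delta\|w\|$ proves (17).

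Now use (17) twice. Since $\rho\le\chi/2$, it first gives $\mu([0,x])\lesssim x^{1+s}$. This implies $\rho\lesssim\delta^s$, and hence $\eta\lesssim\Lambda^{s^2/4}$.

Next take $F$ as in the proposition, and a fixed real $F^0\in C_c^\infty(-\frac18,\frac18)$ equal to 1 on $[-\frac1{16},\frac1{16}]$. Then $\int F_\Lambda d\mu=\langle F^0_\Lambda(H)\xi,F_\Lambda(H)\xi\rangle$. Insert (17) for both vectors. With $f^0=gF^0_\Lambda$,
$$\langle a^\dagger(f^0)\Omega,a^\dagger(f)\Omega\rangle=\langle f^0,f\rangle+O(\delta^2\|f^0\|\|f\|),$$
and (16) follows. ∎

### D. A positive commutator at every energy

For $v(\omega)=\omega$, or a smooth truncation of it, let $b=i(v\partial_\omega+v'/2)$ and $D=d\Gamma(b)$. The family $e^{-i\tau D}He^{i\tau D}$ has a fixed domain and is smooth in $\tau$. Its derivatives at $\tau=0$ are
$$
H^{(k)}=d\Gamma\big((v\partial_\omega)^k\omega\big)+G\phi\big((v\partial_\omega+v'/2)^kg\big). \tag{20}
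$$

**Proposition 4.** *Let $v=\omega$. Every $\lambda>0$ has a neighborhood $I$ on which $1_I(H)H^{(1)}1_I(H)\ge\theta\,1_I(H)$ for some $\theta>0$.*

*Proof.* Otherwise there are unit vectors $\psi_n$, with spectral support in $|H-\lambda|\le1/n$, such that $\limsup\langle\psi_n,H^{(1)}\psi_n\rangle\le0$. I show that no local operation can lower their energy, and then construct one that does.

*Step 1: a limiting state.* Let Lim denote the limit along a fixed free ultrafilter. Give sequences $(x_n)$ with all energy moments bounded the scalar product $\mathrm{Lim}\langle x_n,y_n\rangle$. The spin matrices, the group $e^{it(H-\lambda)}$, and the operators $a(f)$ and $a^\dagger(f)$ act term by term. Here $f\in L^2$ has compact support in $(0,\infty)$, and I use the standard fact that $H^k$ and $H_B^k$ have the same domain.

These operators generate from $\Psi=(\psi_n)$ a separable Hilbert space $\mathfrak h$. On it the group is strongly continuous, with generator $L\ge-\lambda$, and $L\Psi=0$. Continuous functions of $L$ vanishing at infinity act term by term. The commutation relations and relative bounds carry over. Let $\Pi=1_{(-\infty,0)}(L)$.

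For orthonormal $f_i$ supported in $\omega\ge\epsilon$,
$$\sum_{i_1,\dots,i_k}\|a(f_{i_1})\cdots a(f_{i_k})\psi_n\|^2\le\epsilon^{-k}\langle\psi_n,H_B^k\psi_n\rangle .$$
This Hilbert–Schmidt bound survives the limit. There are therefore functions $B_k\in L^2_{\rm loc}((0,\infty)^k;\mathfrak h)$ with $a(f_1)\cdots a(f_k)\Psi=\int\bar f_1\cdots\bar f_kB_k$. Put $B_0=\Psi$ and $|\omega|=\sum_i\omega_i$. The commutation relations give, for almost every $\omega$,
$$
(L+|\omega|)B_k(\omega)=-\sum_ig(\omega_i)\,GB_{k-1}(\omega\setminus\omega_i). \tag{21}
$$

*Step 2: products of $G$ cannot lower the energy.* Let $\mathcal G_k$ be the closed span of the vectors $e^{it_0L}Ge^{it_1L}\cdots G\Psi$ with at most $k$ factors $G$. I claim that $\Pi\mathcal G_k=0$. This is clear for $k=0$; assume it for $k-1$.

Since $L$ has at most countably many eigenvalues, (21) has a unique solution almost everywhere. For $j<k$ it is
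$$
B_j=(-1)^j\prod_ig(\omega_i)\int_{(0,\infty)^j}e^{-\omega\cdot\tau}\,e^{-\tau_{(1)}L}Z_j(\tau)\,d\tau, \tag{22}
$$
where $\tau_{(1)}\le\tau_{(2)}\le\cdots$ are the ordered coordinates and
$$Z_j(\tau)=Ge^{-(\tau_{(2)}-\tau_{(1)})L}G\cdots e^{-(\tau_{(j)}-\tau_{(j-1)})L}G\Psi .$$
For $j\le k$, every exponential in $Z_j$ acts on a subspace where $L\ge0$. So $Z_j$ is continuous and $\|Z_j\|\le2^j$.

Insert (22) into (21). The $i$th term corresponds to the region where $\tau_i$ is the smallest coordinate. With $\tau_k=0$, the result is
$$
(L+|\omega|)B_k=(-1)^k\prod_ig(\omega_i)\,V(\omega),\qquad V(\omega)=\int_{\mathbb R^{k-1}}e^{-\sum_i\omega_i(\tau_i-\min\tau)}Z_k(\tau)\,d\tau .
$$
For $k=1$ this means $V=G\Psi$.

Project onto any cyclic subspace of $L$ in $\mathrm{Ran}\,\Pi$. Represent it as an $L^2$ space on which $-L$ is multiplication by $x>0$. For almost every $x$, the integral for $V(\omega,x)$ converges absolutely and is smooth in $\omega$. Moreover $V(\omega,x)/(|\omega|-x)$ is locally square integrable in $\omega$, because $B_k$ is and $g$ has no zeros. This forces $V(\omega,x)=0$ on the open simplex $|\omega|=x$.

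On that simplex, $V$ is the two-sided Laplace transform of $e^{x\min\tau}Z_k(\tau,x)$ in the variables $\omega_1,\dots,\omega_{k-1}$. Uniqueness of the transform gives $Z_k(\cdot,x)=0$. Thus $\Pi Z_k=0$. Continuing the time differences to the imaginary axis gives $\Pi\mathcal G_k=0$.

Consequently (22) holds for all $j$. The $B_j$ lie in $\mathcal G=\overline{\bigcup_k\mathcal G_k}$, and
$$\|B_j(\omega)\|\le\prod_i2g(\omega_i)/\omega_i .$$

*Step 3: other local operators.* The space $\mathcal G$ is invariant under $G$ and $e^{itL}$. It is therefore invariant under $i[L,G]=-\Delta\sigma_y$, and so under all spin matrices.

Let $x\in\mathcal G$ have all energy moments finite. I show by induction on $j$ that $\Pi a^\dagger(f_1)\cdots a^\dagger(f_j)x=0$. Use $[L,a^\dagger(f)]=a^\dagger(\omega f)+\langle g,f\rangle G$ in Duhamel's formula. The terms containing $G$ have only $j-1$ creation operators, so $\Pi$ annihilates them. For $\Phi\in\mathrm{Ran}\,\Pi$ this leaves
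$$
\langle\Phi,e^{-itL}a^\dagger(f_1)\cdots a^\dagger(f_j)x\rangle=\langle\Phi,a^\dagger(e^{-i\omega t}f_1)\cdots a^\dagger(e^{-i\omega t}f_j)e^{-itL}x\rangle .
$$
The left side is bounded and analytic for $\mathrm{Im}\,t>0$. The right side is bounded and analytic for $\mathrm{Im}\,t<0$, and tends to zero as $\mathrm{Im}\,t\to-\infty$. By Liouville's theorem both vanish. Normal ordering now gives
$$
\Pi X\Psi=0 \tag{23}
$$
for every polynomial $X$ in the spin and boson operators.

Let $\mathcal K_j$ be the space of the spin and the finitely many modes in $\mathrm{Ran}\,P_j$, and let $N_j=d\Gamma(P_j)$. By the bound on $B_k$, the $k$th factorial moment of $N_j$ in $\Psi$ is at most $\mathrm{const}^k$. All exponential moments of $N_j$ are therefore finite.

The vacuum projection of these modes is $\sum_k(-1)^k\binom{N_j}k$, and its partial sums are polynomials bounded by $2^{N_j}$. By dominated convergence, (23) extends to $X=|e\rangle\langle e'|\otimes1$, for any $e,e'\in\mathcal K_j$ with finitely many bosons.

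*Step 4: no energy escapes.* Let $\mu'$ be the spectral measure of $L$ in $G\Psi$; it is supported in $[0,\infty)$. Put $g_1=\omega g'+g/2$, so that $2gg_1=(\omega J)'$. Since $B_1=-g(L+\omega)^{-1}G\Psi$, an integration by parts gives
$$
\mathrm{Lim}\langle\psi_n,G\phi(g_1)\psi_n\rangle=-\iint\frac{(\omega J)'}{x+\omega}\,d\omega\,\mu'(dx)=-\int\omega\|B_1\|^2d\omega .
$$
Here $H^{(1)}=H_B+G\phi(g_1)$. Our assumption thus implies $\mathrm{Lim}\langle\psi_n,H_B\psi_n\rangle\le\int\omega\|B_1\|^2d\omega$.

Let $Q=1-P_j$ and $T_n=\langle\psi_n,d\Gamma(Q\omega Q)\psi_n\rangle$. The operator $\omega-Q\omega Q$ has finite rank, so the limiting expectation of its second quantization is determined by $B_1$. Subtracting it gives
$$
\mathrm{Lim}\,T_n\le\int\omega\|QB_1\|^2d\omega\longrightarrow0\qquad(j\to\infty). \tag{24}
$$

*Step 5: the contradiction.* Choose a unit vector $e$ in some $\mathcal K_{j_0}$, with finitely many bosons and $\langle e,He\rangle<\lambda/8$. This is possible because such vectors are dense in the form domain. For $j\ge j_0$, let $e_i$ be an occupation-number basis of $\mathcal K_j$, and put
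$$X_i=|e\rangle\langle e_i|\otimes1,\qquad\varrho_n=\sum_i|X_i\psi_n\rangle\langle X_i\psi_n| .$$
In the state $\varrho_n$, the factor $\mathcal K_j$ has been reset to $e$ and the other modes are unchanged. The Schwarz inequality gives
$$\mathrm{Tr}\,\varrho_nH\le\langle e,He\rangle+O(T_n+T_n^{1/2}),$$
with a constant independent of $j$. By (24), for large $j$ we have $\mathrm{Lim}\,\mathrm{Tr}\,\varrho_nH<\lambda/4$. Hence $\mathrm{Lim}\,\mathrm{Tr}\,\varrho_n1_{[0,\lambda/2]}(H)\ge1/2$.

On the other hand, (23) gives $\mathrm{Lim}\|1_{[0,\lambda/2]}(H)X_i\psi_n\|=0$ for each $i$. The sum over $i$ converges uniformly in $n$, since $N_j$ has bounded mean. This is a contradiction. ∎

### E. Decay of each frequency band

I use the following form of Mourre theory [19]. Suppose that all iterated commutators of a self-adjoint $D$ with $F(H)$ are bounded, for every $F\in C_c^\infty$. Suppose also that $1_I(H)\,i[H,D]\,1_I(H)\ge\theta1_I(H)$ on an open interval $I$, with $\theta>0$. Then for $f\in C_c^\infty(I)$ and every $k$,
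$$
\|(1+D^2)^{-k/2}e^{-itH}f(H)(1+D^2)^{-k/2}\|\lesssim(1+|t|)^{-k}.
$$
The bound is uniform over any countable family that satisfies the hypotheses uniformly, as one sees by applying it to the direct sum.

**Proposition 5.** *Fix $f\in C_c^\infty(\frac1{128},\frac1{16})$. For every $k$, uniformly in $\Lambda\in2^{\mathbb Z}$,*
$$
\Big|\int f(x/\Lambda)e^{-ixt}\mu(dx)\Big|\lesssim(1+\Lambda|t|)^{-k}. \tag{25}
$$

*Proof.* I apply the cited theorem to $H/\Lambda$, with $I=(\frac1{128},\frac1{16})$. Its regularity hypothesis follows, by the Helffer–Sjöstrand formula, from bounds
$$\|r(\Lambda)^{1/2}H^{(k)}r(\Lambda)^{1/2}\|\lesssim1 .$$

*Small $\Lambda$.* Take $v=\omega\vartheta(\omega/\Lambda)$, where $\vartheta\ge0$ is smooth, equals 1 on $[0,1/2]$, and vanishes beyond $3/4$. The required bounds follow from (9) and (20).

Choose $F\in C_c^\infty(\frac1{256},\frac14)$ with $0\le F\le1$ and $F=1$ on $I$. On the range of $F(H^0/\Lambda)$, the fast system is in its ground state by Lemma 2, and every slow boson has $\omega<\Lambda/4$. There
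$$d\Gamma(v)=H_B^<=H^0-e_\Lambda\ge\Lambda/300 .$$
Since $d\Gamma(v)\ge0$ commutes with $H^0$, it follows that $d\Gamma(v)\ge(\Lambda/300)F(H^0/\Lambda)^2$. By (9) and (10), $H^{(1)}/\Lambda\ge1/300-O(\delta)$ on the range of $1_I(H/\Lambda)$.

*Large $\Lambda$.* Take $v=\omega$. Each $H^{(k)}$ is form bounded by $H+1$, and $H^{(1)}-H$ is bounded relative to $(H+1)^{1/2}$. Thus $H^{(1)}/\Lambda\ge1/128-O(\Lambda^{-1/2})$ on the same spectral range.

*The remaining values of $\Lambda$.* There are finitely many. For these, take $v=\omega$ and use Proposition 4 with a partition of unity.

It remains to bound $\|D^k\xi\|\le2\|D^k\Omega\|$ uniformly. For both choices of $v$, each power of $b$ is a polynomial in $\omega\partial_\omega$ with uniformly bounded coefficients. On the $n$-boson component of $\Omega$, the operator $D^k$ is a sum of $n^k$ products, each acting on at most $k$ variables. Also $n^{2k}\lesssim n!/(n-l)!$ for $l=\min(n,2k)$.

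Summing over $n$ therefore bounds $\|D^k\Omega\|$ by finitely many $L^2$ norms of derivatives of the $A_l$ with $l\le2k$. These are finite by (12). ∎

## III. RESULTS

**Theorem.** *Let $\Delta,\alpha,\omega_c>0$ and $0<s\le1$, and assume (4). Then for every $\gamma<s^2/4$,*
$$
c(t)=\chi^2W(t)+O(|t|^{-1-s-\gamma})\qquad(|t|\to\infty). \tag{26}
$$
*The measure $\mu$ has a density $S(\omega)$ that is infinitely differentiable on $(0,\infty)$. For every $k\ge0$,*
$$
(\omega\partial_\omega)^k\big[S(\omega)-\chi^2J(\omega)\big]=O(\omega^{s+\gamma})\qquad(\omega\downarrow0). \tag{27}
$$
*These conclusions hold in particular for $s=1$, $h=0$, $\alpha<1$, and for all $s$ and $\alpha$ when $h\ne0$.*

*Proof.* We may take $\gamma>0$. Choose $f$ as in Proposition 5, with $\sum_{\Lambda\in2^{\mathbb Z}}f(x/\Lambda)=1$ for $x>0$. Define
$$
d_\Lambda(t)=\int f(x/\Lambda)e^{-ixt}\,[\mu(dx)-\chi^2J(x)\,dx].
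$$
For small $\Lambda$, Proposition 3 with $F(x)=f(x)e^{-i\Lambda tx}$ gives
$$|d_\Lambda(t)|\lesssim\Lambda^{1+s+s^2/4}(1+\Lambda|t|)^3 .$$
For all $\Lambda$, Proposition 5 and integration by parts in the term with $J$ give
$$|d_\Lambda(t)|\lesssim(1+\Lambda|t|)^{-k'}\qquad\text{for every }k' .$$
Take a weighted geometric mean, with a small weight on the second bound and $k'$ large. For every $k$ this yields
$$
|d_\Lambda(t)|\lesssim\Lambda^{1+s+\gamma}(1+\Lambda|t|)^{-k}.
$$
When $\Lambda$ is not small, the second bound alone implies this estimate.

Since $\mu$ has no atom at zero, summing over $\Lambda$ with $k\ge3$ proves (26). Fourier inversion of $d_\Lambda$ proves that the density is smooth and gives (27). The last assertion is Lemma 1. ∎

For Ohmic damping, let $\chi_0=\chi/2$ be the response to the bias $2h$. The theorem then reads
$$
C(t)=-\frac{2\alpha\chi_0^2}{t^2}+O(t^{-2-\gamma}),\qquad\gamma<\tfrac14 . \tag{28}
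$$
The absorptive susceptibility is $\chi''(\omega)=\pi S(\omega)$ for $\omega>0$. The case $k=0$ of (27) is thus the Shiba relation, pointwise in frequency and with an error bound.

## IV. DISCUSSION

### A. The case $0<\alpha<1/2$

However weak the damping, (28) shows that $C(t)$ is negative for all sufficiently large $t$. Its oscillations about zero therefore stop after a finite time. By (25), any part of the spectrum bounded away from zero frequency contributes less than every inverse power of $t$. The inelastic peaks leave no oscillating algebraic tail.

The approximation of Ref. [2] contains the DBGA kernel at the shifted arguments $\omega\pm\Delta$. At zero temperature this introduces branch points at $\omega=\pm\Delta$. The theorem shows that the exact spectrum is smooth there.

### B. The case $1/2\le\alpha<1$

At $\alpha=1/2$, the known solution in the scaling limit has $\chi_0=4/\pi\Gamma_0$ and $C(t)\simeq-(4/\pi\Gamma_0t)^2$, with $\Gamma_0=\pi\Delta^2/2\omega_c$. This agrees with (28).

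In the Kondo regime, (28) proves the decay proposed in Ref. [2] and fixes its sign and amplitude. At zero temperature, the two-exponential form of Ref. [2] can describe at most an intermediate range of times.

The sign has a direct meaning. Suppose $\sigma_z$ is measured in the unbiased ground state and found to be $+1$. By spin-flip symmetry, its later average is exactly $C(t)$. At long times the particle is slightly more likely to be in the *other* well, by an excess probability $2\alpha\chi_0^2/t^2$.

### C. Bias and sub-Ohmic damping

With any nonzero bias, (28) holds also for $\alpha\ge1$, including couplings at which the unbiased spin is localized. For $s<1$, the theorem gives
$$
C(t)\simeq-\tfrac12\alpha\chi^2\,\Gamma(1+s)\sin(\pi s/2)\,\omega_c^{1-s}\,t^{-1-s}
$$
for every biased system, and for every unbiased system with finite susceptibility.

The results are restricted to zero temperature, and they do not cover the critical point or the unbiased localized phase. The constants are not shown to be uniform as $\Delta/\omega_c\to0$, and I do not expect the error exponent to be optimal.

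To summarize, the single static condition (4) determines the real-time tail of the spin correlation function. That tail is the free bath correlation multiplied by the square of the static susceptibility.
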